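\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title{An Optimal Volumetric Zone Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a sharp volumetric form of Fejes T\'oth's zone conjecture: if $v_1,\dots,v_n$ are points of the unit sphere and $\delta_1,\dots,\delta_n$ are positive numbers with sum $\tau<\pi/2$, then
\begin{equation*}
	\sigma\{x:|\langle v_k,x\rangle|\geq\sin\delta_k\text{ for all }k\}\geq\sigma\{x:|x_1|\geq\sin\tau\},
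\end{equation*}
where $\sigma$ is the surface measure. Thus zones of a given total width never cover more of the sphere than a single zone of that width. The same holds for spherical segments, and we determine the cases of equality. The maximum principle behind the proof also shows that planks covering the unit sphere of a Euclidean space of dimension at least $3$ have total width at least $2$. This settles a conjecture recorded by Glazyrin, Karasev and Polyanskii.
\end{abstract}

\maketitle

\section{Introduction}

A plank of width $w$ in Euclidean space is the closed set lying between two parallel hyperplanes at distance $w$. Answering a question of Tarski, Bang \cite{Bang} proved that planks which cover a convex body have total width at least the minimal width of the body. Ball \cite{Ball91} later obtained an affine invariant version for symmetric bodies.

In 1973, Fejes T\'oth \cite{FT} posed the corresponding problem on the sphere. Let $\Sph^m$ be the unit sphere of $\R^{m+1}$ and let $\sigma$ be its surface measure, normalized to have total mass $1$. The \emph{latitude} of $x\in\Sph^m$ with respect to a unit vector $v$ is $\theta_v(x)=\arcsin\langle v,x\rangle$. A \emph{segment} with axis $v$ is a set of the form
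\begin{equation*}
	\{x\in\Sph^m:a\leq\theta_v(x)\leq b\},\qquad -\pi/2\leq a<b\leq\pi/2.
\end{equation*}
Its \emph{width} is $b-a$, and it is a \emph{zone} if $a=-b$. Fejes T\'oth conjectured that zones covering the sphere have total width at least $\pi$, and this was proved by Jiang and Polyanskii \cite{JP}. Adapting Ball's solution of the complex plank problem \cite{Ball01}, Ortega-Moreno found a different proof for zones of equal width, which he stated as follows.

\begin{theorem}[\cite{JP,OM}]\label{optimalplank}
Given unit vectors $v_1,\dots,v_n$ in a real Hilbert space, some unit vector $x$ satisfies $|\langle v_k,x\rangle|\geq\sin(\pi/2n)$ for every $k$.
\end{theorem}

Zhao \cite{Zhao} shortened this proof. Glazyrin, Karasev and Polyanskii \cite{GKP1} extended it to zero sets of polynomials and deduced that segments covering the sphere have total width at least $\pi$. More recently, Mart\'inez and Ortega-Moreno \cite{MOM} proved the related strong polarization inequality, and a weighted version appears in \cite{GOP}. These results assert the existence of a point. They do not determine how much of the sphere must remain uncovered when the total width is less than $\pi$.

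For the Euclidean ball that question was raised by K.~Bezdek \cite{Bezdek}, and it was recently answered by Bakaev and Polyanskii.

\begin{theorem}[\cite{BP}]\label{ballpartial}
Among finite families of planks of total width $W<2$, the largest volume of the unit ball is covered by a single plank of width $W$ centred at the origin.
\end{theorem}

The purpose of this paper is to answer the question on the sphere.

\begin{theorem}\label{mainthm}
Let $m\geq2$ and let $S_1,\dots,S_n\subset\Sph^m$ be segments of total width $2\tau<\pi$. Then
\begin{equation}\label{mainineq}
	\sigma(S_1\cup\dots\cup S_n)\leq\sigma\{x\in\Sph^m:|x_1|\leq\sin\tau\}.
\end{equation}
Equality holds if and only if $S_1\cup\dots\cup S_n$ is a zone of width $2\tau$.
\end{theorem}

The right side of (\ref{mainineq}) is less than $1$, so Theorem \ref{mainthm} contains the covering theorems of \cite{JP} and \cite{GKP1} for zones and segments. In the setting of Theorem \ref{optimalplank}, it says that for $0<\alpha<\pi/2n$,
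\begin{equation}\label{equalzones}
	\sigma\{x:|\langle v_k,x\rangle|\geq\sin\alpha\text{ for all }k\}\geq\sigma\{x:|x_1|\geq\sin n\alpha\}.
\end{equation}
Theorem \ref{optimalplank} follows by compactness as $\alpha\to\pi/2n$. We also get a sharpening of Theorem \ref{ballpartial} for planks symmetric about the origin, because $\sigma$ projects to the uniform measure on the unit ball of $\R^{m-1}$. If such planks have half-widths $t_k$ and $\sum\arcsin t_k<\pi/2$, then they cover no more of the ball than the symmetric plank of half-width $\sin(\sum\arcsin t_k)$.

The bound (\ref{mainineq}) is attained by segments of any prescribed widths, and for zones it is the best bound in terms of the total width. It is not attained by $n\geq2$ zones. For $n$ zones of equal width, Kunisky \cite{Kun} has conjectured that the union is largest when the axes are evenly spaced in a plane. That would be stronger than (\ref{equalzones}), and we do not prove it here.

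As a second application of our method, we show that the union bound on a sphere of small dimension controls coverings of all spheres of larger dimension. Let $\sigma_q$ be the distribution of a coordinate of a uniform random point of $\Sph^q$.

\begin{theorem}\label{thm2}
Let $1\leq q\leq m$ be integers, let $v_1,\dots,v_n\in\Sph^m$, and let $E_1,\dots,E_n$ be closed subsets of $[-1,1]$ with
\begin{equation*}
	\sum_{k=1}^n\sigma_q(E_k)<1.
\end{equation*}
Then there exists $x\in\Sph^m$ such that $\langle v_k,x\rangle\notin E_k$ for all $k$.
\end{theorem}

The case $q=1$ is again the covering theorem for segments. Since $\sigma_2$ is uniform on $[-1,1]$, the case $q=2$ gives the following.

\begin{corollary}\label{cor}
If $m\geq2$ and finitely many planks in $\R^{m+1}$ cover $\Sph^m$, then their total width is at least $2$.
\end{corollary}

So from dimension $3$ on, Bang's bound for the ball holds even if the planks cover only the boundary. For $m=2$ this is the classical area argument of Moese \cite{Moese}. For $m\geq3$ it is Conjecture 1.17 of \cite{GKP1}, restated as an open problem in \cite{GKP2}, and it was known for at most three planks.

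As in \cite{Ball01,OM}, our strategy is to maximize a function on the sphere and examine it along great circles through the maximum. In place of a product of linear forms, we use a sum of functions, one for each segment, whose second derivatives are bounded below. For Theorem \ref{mainthm}, each summand is adapted to the uncovered set, so that the sum could have no maximum at all if this set were too small. The reduction to one direction at a time, with weights proportional to the widths, parallels the use of the Brunn--Minkowski inequality in \cite{BP}. The translations used in \cite{BP} are not available on the sphere, and we replace them with a construction from optimal transport.

\subsection{Organization of the paper} Section 2 introduces creased functions and reduces inequality (\ref{mainineq}) to an existence theorem for them, which is proved in Section 3. Section 4 treats the case of equality. Section 5 contains the proof of Theorem \ref{thm2} and can be read independently.

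\section{Creased Functions}

In Sections 2--4 we fix $m\geq2$ and write $\Sph=\Sph^m$. We let $d$ be the geodesic distance and put
\begin{equation*}
	c_p(x)=\tfrac12d(x,p)^2,\qquad \sinc r=\frac{\sin r}{r},\qquad \Gamma(\tau)=\sigma\{x:|x_1|>\sin\tau\}.
\end{equation*}
For $V\in x^\perp$ let $\exp_xV=(\cos|V|)\,x+(\sinc|V|)\,V$. The map $\exp_x$ is $1$-Lipschitz. It sends $\{|V|<\pi\}$ diffeomorphically onto $\Sph\setminus\{-x\}$, with Jacobian $(\sinc|V|)^{m-1}$. If $p=\exp_xV$ and $r=|V|<\pi$, then $\nabla c_p(x)=-V$, and the eigenvalues of the Hessian $\nabla^2c_p(x)$ are $1$ and $r\cot r\leq1$.

The \emph{equator} of a unit vector $v$ is $\Sph\cap v^\perp$, and its \emph{meridians} are the great circles through $\pm v$. Great circles are always parametrized by arc length.

To motivate the definition below, consider the function $u=-\frac12(\tau-|\theta_v|)_+^2$. It is constant outside the zone of width $2\tau$. Along a meridian, its second derivative inside the zone is $-1$, except for a corner of size $2\tau$ at the equator. If we spread this corner over a segment of width $w$, we gain $2\tau/w$ in the second derivative there. Averaging over all the segments with weights $w/2\tau$, the gain in each segment just balances the common loss of $1$. We will keep these features of $u$ and replace the two caps on which it is constant by an arbitrary set of the same measure.

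\begin{definition}
Let $u:\Sph\to\R$ be continuous. We denote by $\partial u(x)$ the set of $p\in\Sph$ for which $u+c_p$ attains its minimum over $\Sph$ at $x$, and we put $\partial u(K)=\bigcup_{x\in K}\partial u(x)$. A vector $V\in x^\perp$ \emph{supports} $u$ at $x$ if $|V|\leq\pi$ and $\exp_xV\in\partial u(x)$.

We say that $u$ is \emph{$\tau$-creased} with axis $v$ if it has a supporting vector at every point, and at every point of the equator of $v$ it has two supporting vectors $V$ and $V+tv$ with $t\geq2\tau$.
\end{definition}

The set $\partial u(x)$ is the $c$-subdifferential of optimal transport theory; see \cite{McCann}. If $K$ is compact, then so is $\partial u(K)$. If $V$ supports $u$ at $x$, then $u(\exp_xW)\geq u(x)+\frac12|V|^2-\frac12d(\exp_xW,\exp_xV)^2$, and since $\exp_x$ is $1$-Lipschitz,
\begin{equation}\label{support}
	u(\exp_xW)\geq u(x)+\langle V,W\rangle-\tfrac12|W|^2\qquad\text{for all }W\in x^\perp.
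\end{equation}

We will deduce Theorem \ref{mainthm} from the following existence theorem.

\begin{theorem}\label{existence}
Let $v\in\Sph$, let $0<\tau<\pi/2$, and let $\mu$ be a Borel measure on $\Sph$ with $\mu(\Sph)\leq\Gamma(\tau)$. Then there is a $\tau$-creased function $u$ with axis $v$ such that
\begin{equation}\label{mass}
	\sigma(\partial u(K))\geq\mu(K)\qquad\text{for every compact }K\subset\Sph.
\end{equation}
\end{theorem}

The deduction uses two lemmas. The first one spreads a crease over a segment, and is a continuous form of the subdivision into parallel segments used in \cite{GKP1}. Given a segment $S=\{a\leq\theta_v\leq b\}$, define a continuous function $\ell$ on $[-\pi/2,\pi/2]$ by $\ell(0)=0$ and
\begin{equation*}
	\ell'(\theta)=-\int_\theta^{\pi/2}\mathbf{1}_{[a,b]}\quad(\theta>0),\qquad
	\ell'(\theta)=\int_{-\pi/2}^{\theta}\mathbf{1}_{[a,b]}\quad(\theta<0),
\end{equation*}
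and put $g_S=\ell\circ\theta_v$. Given a great circle $\gamma$, let $N_v$ be the measure on $\R$ with an atom of mass $|\langle v,\gamma'(s)\rangle|$ at each $s$ where $\gamma$ crosses the equator of $v$. If $\gamma$ lies in that equator, we set $N_v=0$.

\begin{lemma}\label{spread}
Let $u$ be $\tau$-creased with axis $v$, and let $S$ be a segment of width $w$ with axis $v$. Let $\gamma$ be a great circle and $\vartheta=\theta_v\circ\gamma$. Then, in the sense of distributions,
\begin{equation}\label{second}
	(u\circ\gamma)''\geq-1+2\tau N_v,\qquad (g_S\circ\gamma)''\geq\mathbf{1}_S(\gamma)\,(\vartheta')^2-wN_v.
\end{equation}
Away from $S$ and the equator, $g_S$ is smooth and subharmonic, and it is locally constant on any open subset on which it is harmonic.
\end{lemma}

\begin{proof}
By (\ref{support}), a supporting vector $V$ at $\gamma(s_0)$ gives a line of slope $\langle V,\gamma'(s_0)\rangle+s_0$ that touches the graph of $u(\gamma(s))+s^2/2$ from below at $s_0$. Hence this function is convex. At a crossing of the equator there are two such lines, whose slopes differ by at least $2\tau|\langle v,\gamma'(s_0)\rangle|$. This proves the first inequality.

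The second is trivial if $\gamma$ lies in the equator, so suppose it does not. Differentiating $\sin\vartheta=\langle v,\gamma\rangle$ twice gives $\vartheta''=-(1-(\vartheta')^2)\tan\vartheta$ away from the poles. Therefore, apart from isolated points,
\begin{equation*}
	(g_S\circ\gamma)''=\mathbf{1}_{[a,b]}(\vartheta)(\vartheta')^2-\ell'(\vartheta)\tan\vartheta\,(1-(\vartheta')^2).
\end{equation*}
We have $|\vartheta'|\leq1$ and $\ell'(\theta)\tan\theta\leq0$, so the right side is at least $\mathbf{1}_S(\gamma)(\vartheta')^2$. Since $\ell'(\pm\pi/2)=0$, the derivative of $g_S\circ\gamma$ is continuous except at crossings of the equator. There it jumps by $-w|\vartheta'|=-w|\langle v,\gamma'\rangle|$. This proves the second inequality.

Finally, $g_S$ is constant near any pole that is not in $S$. At the other points outside $S$ and the equator, $\Delta g_S=-(m-1)\ell'(\theta_v)\tan\theta_v$. This is nonnegative and vanishes only where $\ell'(\theta_v)=0$.
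\end{proof}

The second lemma converts (\ref{mass}) into a bound on the Laplacian. It is an instance of the Alexandrov--Bakelman--Pucci argument, in the Riemannian form due to Cabr\'e \cite{Cabre}; for the Jacobian formula see also \cite{CMS}. For a continuous function $u$, the inequality $\Delta u\geq\eta$ is meant in the sense of distributions. We recall the classical fact that it is equivalent to the following comparison property: on every sufficiently small cap $D$, the solution of $\Delta\phi=\eta$ with $\phi=u$ on $\partial D$ satisfies $u\leq\phi$.

\begin{lemma}\label{laplace}
Let $u:\Sph\to\R$ be continuous, let $O\subset\Sph$ be open, and let $\beta\geq1$. Suppose that $\sigma(\partial u(K))\geq\beta\sigma(K)$ for every compact $K\subset O$. Then
\begin{equation*}
	\Delta u\geq m(\beta^{1/m}-1)\qquad\text{in }O.
\end{equation*}
If $u$ is harmonic in $O$, then it is locally constant there.
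\end{lemma}

\begin{proof}
Let $\phi$ be a smooth function on an open set and put $T(y)=\exp_y\nabla\phi(y)$. Where $|\nabla\phi(y)|<\pi$, let $A(y)=\nabla^2\phi(y)+\nabla^2c_p(y)$ with $p=T(y)$. Let $G$ be the set where $|\nabla\phi|<\pi$ and $A$ is positive semidefinite.

Suppose that $\phi+c_p$ has a local minimum at $y$. Then $y\neq-p$, because $c_p$ decreases at rate $\pi$ in every direction from $-p$. The first and second derivative tests now give
\begin{equation}\label{contact}
	y\in G\qquad\text{and}\qquad p=T(y).
\end{equation}
Differentiating the identity $\nabla\phi(y)=-\nabla c_{T(y)}(y)=\exp_y^{-1}T(y)$ shows that $DT(y)$ is the composition of $A(y)$ with the differential of $\exp_y$ at $\nabla\phi(y)$. The trace of $A$ is at most $\Delta\phi+m$, so the arithmetic-geometric mean inequality yields
\begin{equation}\label{jacobian}
	|\det DT|\leq(\sinc|\nabla\phi|)^{m-1}\Bigl(1+\frac{\Delta\phi}{m}\Bigr)^m\qquad\text{on }G.
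\end{equation}

Now let $D$ be a small open cap with closure in $O$, and let $-m<\eta<m(\beta^{1/m}-1)$. Let $\phi$ solve $\Delta\phi=\eta$ in $D$ with $\phi=u$ on $\partial D$. For the first assertion it suffices to show that $u\leq\phi$, since we may then let $\eta$ increase to $m(\beta^{1/m}-1)$.

If this fails, then for some $\varepsilon>0$ the open set $\Omega=\{x\in D:u(x)>\phi(x)+\varepsilon\}$ is nonempty, and its closure lies in $D$. Let $x\in\Omega$ and $p\in\partial u(x)$. On the boundary of $\Omega$ we have
\begin{equation*}
	\phi+\varepsilon+c_p=u+c_p\geq u(x)+c_p(x)>\phi(x)+\varepsilon+c_p(x).
\end{equation*}
Hence $\phi+c_p$ has a local minimum in $\Omega$, and $p\in T(\Omega\cap G)$ by (\ref{contact}). By (\ref{jacobian}) and the area formula, every compact $K\subset\Omega$ satisfies
\begin{equation*}
	\beta\sigma(K)\leq\sigma(\partial u(K))\leq(1+\eta/m)^m\sigma(\Omega).
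\end{equation*}
As $(1+\eta/m)^m<\beta$, this is false when $\sigma(K)$ is close to $\sigma(\Omega)$.

For the last assertion, suppose that $u$ is harmonic and that $\nabla u\neq0$ on a closed cap $K\subset O$. Taking $\phi=u$ in (\ref{contact}) and (\ref{jacobian}), we get $\partial u(K)\subset T(K\cap G)$ and $|\det DT|<1$ on $K\cap G$. Thus $\sigma(\partial u(K))<\sigma(K)$, a contradiction.
\end{proof}

We return to the segments of Theorem \ref{mainthm}. Let $S_k$ have axis $v_k$ and width $w_k$, and put
\begin{equation*}
	\lambda_k=\frac{w_k}{2\tau},\qquad g_k=g_{S_k},\qquad \vartheta_k=\theta_{v_k}\circ\gamma.
\end{equation*}
Note that $\sum\lambda_k=1$. Let $U$ be the open set obtained by removing from $\Sph$ all the segments $S_k$ and all their equators. Inequality (\ref{mainineq}) says that $\sigma(U)\geq\Gamma(\tau)$.

\begin{proposition}\label{location}
Let $\varepsilon>0$ satisfy $(1+2\varepsilon)\tau<\pi/2$, and let $O\subset U$ be open. For each $k$, let $u_k$ be $(1+2\varepsilon)\tau$-creased with axis $v_k$, and suppose that $\sigma(\partial u_k(K))\geq(1+\varepsilon)\sigma(K)$ for every compact $K\subset O$. Then every maximum point of
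\begin{equation*}
	F=\sum_{k=1}^n\bigl(\lambda_ku_k+(1+\varepsilon)g_k\bigr)
\end{equation*}
lies in $U\setminus O$.
\end{proposition}

\begin{proof}
By (\ref{second}), along every great circle $\gamma$,
\begin{equation}\label{sum}
	(F\circ\gamma)''\geq-1+(1+\varepsilon)\sum_{k=1}^n\mathbf{1}_{S_k}(\gamma)(\vartheta_k')^2+\varepsilon\sum_{k=1}^nw_kN_{v_k}.
\end{equation}
In particular $F\circ\gamma$ has one-sided derivatives, and the left one never exceeds the right one. So if $x=\gamma(0)$ is a maximum point of $F$, then $F\circ\gamma$ is differentiable at $0$ with derivative $0$.

If $x$ were on the equator of $v_k$, we could take for $\gamma$ a meridian of $v_k$, and (\ref{sum}) would force a corner at $0$. If $x$ were in $S_k$, we could take a meridian of $v_k$ with $\gamma([0,s_0])\subset S_k$ for some $s_0>0$. Then $|\vartheta_k'|=1$ almost everywhere, so $(F\circ\gamma)''\geq\varepsilon$ on $(0,s_0)$ and $F(\gamma(s_0))>F(x)$. Hence $x\in U$.

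Finally, Lemmas \ref{spread} and \ref{laplace} give $\Delta F\geq m((1+\varepsilon)^{1/m}-1)>0$ in $O$, so $x\notin O$.
\end{proof}

\begin{proof}[Theorem \ref{existence} implies inequality (\ref{mainineq})]
Suppose that $\sigma(U)<\Gamma(\tau)$. For small $\varepsilon>0$ we have $(1+2\varepsilon)\tau<\pi/2$ and
\begin{equation*}
	(1+\varepsilon)\sigma(U)\leq\Gamma((1+2\varepsilon)\tau).
\end{equation*}
Apply Theorem \ref{existence} for each axis $v_k$, with $(1+2\varepsilon)\tau$ in place of $\tau$ and with $\mu=(1+\varepsilon)\sigma|_U$. The resulting functions satisfy the hypotheses of Proposition \ref{location} with $O=U$. So the continuous function $F$ has no maximum on $\Sph$, which is absurd.
\end{proof}

\section{The Proof of Theorem \ref{existence}}

Let $H$ be the equator of $v$. The proof has two steps. We first solve a discrete problem, in which $\mu$ has finite support and the crease is required at only finitely many points of $H$. We then pass to the limit.

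Let $X\subset\Sph\setminus H$ and $Y\subset H$ be finite sets, with $Y$ nonempty. Given real numbers $a_z$ for $z\in X\cup Y$, which we call heights, consider the Laguerre cells of semi-discrete optimal transport,
\begin{equation*}
	C_z=\{p\in\Sph:a_z+c_p(z)\leq a_{z'}+c_p(z')\text{ for all }z'\in X\cup Y\}.
\end{equation*}
These compact sets cover $\Sph$. Any two of them meet in a null set, since for $z\neq z'$ the function $p\mapsto c_p(z)-c_p(z')$ has the nonzero gradient $\exp_p^{-1}z'-\exp_p^{-1}z$ at every $p\neq-z,-z'$.

For $h\in Y$, call $C_h$ \emph{tall} if it contains points $\exp_hV$ and $\exp_h(V+tv)$, where $V\in h^\perp$, $t\geq2\tau$, and both $V$ and $V+tv$ have length at most $\pi$. The first step rests on the following estimate.

\begin{lemma}\label{cells}
If none of the cells $C_h$ with $h\in Y$ is tall, then
\begin{equation*}
	\sum_{h\in Y}\sigma(C_h)\leq1-\Gamma(\tau).
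\end{equation*}
\end{lemma}

For the second step we need a compactness statement.

\begin{lemma}\label{compact}
Let $(u_j)$ be a sequence of continuous functions on $\Sph$, each having a supporting vector at every point. After adding constants and passing to a subsequence, $u_j$ converges uniformly to a function $u$ with the following properties.
\begin{itemize}
	\item[(i)] If $V_j$ supports $u_j$ at $x_j$, and $(x_j,V_j)\to(x,V)$ along a subsequence, then $V$ supports $u$ at $x$.
	\item[(ii)] If each $u_j$ satisfies (\ref{mass}) for a measure $\mu_j$, and $\mu_j\to\mu$ weakly, then $u$ satisfies (\ref{mass}) for $\mu$.
\end{itemize}
\end{lemma}

Before proving the lemmas, we show how they give the theorem. We use the lemma of Knaster, Kuratowski and Mazurkiewicz \cite{KKM}: if closed subsets $A_z$ of a simplex are indexed by its vertices, and each face is covered by the sets indexed by the vertices of that face, then all the sets have a point in common.

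\begin{proof}[Lemmas \ref{cells} and \ref{compact} imply Theorem \ref{existence}]
Suppose first that $\mu$ consists of masses $\mu_x>0$ at the points $x\in X$, with total at most $\Gamma(\tau)$. Given heights, call $x\in X$ \emph{satisfied} if $\sigma(C_x)\geq\mu_x$, and call $h\in Y$ \emph{satisfied} if $C_h$ is tall. Some point is always satisfied, for otherwise Lemma \ref{cells} would make the total measure of the cells less than $1$.

Fix $L>\frac12\pi^2|X\cup Y|$. To a point $(\xi_z)$ of the standard simplex in $\R^{X\cup Y}$ assign the heights $a_z=-L\xi_z$, and let $A_z$ be the set of points of the simplex for which $z$ is satisfied. When heights converge, every limit of points of the cells $C_z$ belongs to the cell of $z$ for the limiting heights. It follows that $A_z$ is closed. If $\xi_z=0$, then $C_z$ is empty, because some $z'$ has $a_{z'}<-\pi^2/2$; so $z$ is not satisfied. The Knaster--Kuratowski--Mazurkiewicz lemma therefore gives heights for which every point of $X\cup Y$ is satisfied. With these heights, put
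\begin{equation*}
	\psi(p)=\min_{z\in X\cup Y}\bigl(a_z+c_p(z)\bigr),\qquad u(y)=\max_{p\in\Sph}\bigl(\psi(p)-c_p(y)\bigr).
\end{equation*}
We have $u+c_p\geq\psi(p)$ for all $p$. So any $p$ attaining the maximum that defines $u(y)$ belongs to $\partial u(y)$, and $u$ has a supporting vector at every point. Moreover $u(z)\leq a_z$ for $z\in X\cup Y$, and every $p\in C_z$ gives $\psi(p)-c_p(z)=a_z$. Hence $C_z\subset\partial u(z)$. Since the cells overlap in null sets, $u$ satisfies (\ref{mass}). Since the cells $C_h$ are tall, $u$ has two supporting vectors $V$ and $V+tv$, with $t\geq2\tau$, at each point of $Y$.

For general $\mu$, choose finitely supported measures $\mu_j$ on $\Sph\setminus H$ with the same total mass as $\mu$ that converge weakly to $\mu$. Let $Y_j$ be a finite $(1/j)$-net in $H$, and let $u_j$ be the function just constructed for $\mu_j$ and $Y_j$. The limit $u$ given by Lemma \ref{compact} is $\tau$-creased by (i), and it satisfies (\ref{mass}) by (ii).
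\end{proof}

\begin{proof}[Proof of Lemma \ref{compact}]
If $p\in\partial u_j(x)$, then $u_j(y)-u_j(x)\geq c_p(x)-c_p(y)\geq-\pi d(x,y)$. So each $u_j$ is $\pi$-Lipschitz, and the Arzel\`a--Ascoli theorem provides $u$. Property (i) follows by passing to the limit in the definition of a supporting vector.

For (ii), let $K$ be compact and let $\Omega$ be an open set containing $\partial u(K)$. By (i) and compactness, there is a closed neighbourhood $K'$ of $K$ such that $\partial u_j(K')\subset\Omega$ for all large $j$. Hence
\begin{equation*}
	\sigma(\Omega)\geq\liminf_{j\to\infty}\mu_j(K')\geq\mu(K).
\end{equation*}
Taking the infimum over $\Omega$ gives (\ref{mass}).
\end{proof}

Lemma \ref{cells} depends on a monotonicity property of the squared distance. It is closely related to Loeper's maximum principle on the sphere \cite{Loeper}, and we give a direct proof.

\begin{lemma}\label{monotone}
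Let $h,h'\in H$, let $W$ be orthogonal to $h$ and $v$, and put $p_t=\exp_h(W+tv)$ for $|W|^2+t^2\leq\pi^2$. Then
\begin{equation*}
	c_{p_t}(h')-c_{p_t}(h)
\end{equation*}
is an even function of $t$ that does not increase with $|t|$.
\end{lemma}

\begin{proof}
Put $\rho=d(h,p_t)=(|W|^2+t^2)^{1/2}$, $r=d(h',p_t)$ and $\omega=d(h,h')$. Since $h'$ is orthogonal to $v$,
\begin{equation}\label{cosine}
	\cos r=\cos\rho\cos\omega+\langle W,h'\rangle\sinc\rho.
\end{equation}
So $r$ is a continuous function of $\rho\in[|W|,\pi]$. For $|W|<\rho<\pi$ the point $p_t$ is not in $H$, so $0<r<\pi$ and this function is smooth. We must show that $rr'\leq\rho$, or equivalently that $r'\sin r\leq\rho\sinc r$.

Differentiate (\ref{cosine}), and then use (\ref{cosine}) to eliminate $\langle W,h'\rangle$. This gives
\begin{equation*}
	r'\sin r=\Bigl(\frac{1}{\sin\rho}-\frac{\cos\rho}{\rho}\Bigr)\cos\omega-\Bigl(\cot\rho-\frac1\rho\Bigr)\cos r.
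\end{equation*}
The coefficient of $\cos\omega$ is positive, and $\cos\omega\leq\cos(\rho-r)$ by the triangle inequality. Therefore
\begin{align*}
	r'\sin r&\leq\frac{\cos(\rho-r)-\cos\rho\cos r}{\sin\rho}+\frac{\cos r-\cos\rho\cos(\rho-r)}{\rho}\\
	&=\sin r+\sinc\rho\,\sin(\rho-r)\\
	&=\rho\sinc r+(\rho-r)\bigl(\sinc\rho\,\sinc(\rho-r)-\sinc r\bigr).
\end{align*}
It remains to check that the last term is not positive. If $r\leq\rho$, then $\sinc\rho\,\sinc(\rho-r)\leq\sinc\rho\leq\sinc r$. If $r>\rho$, put $y=r-\rho$. Since $\cos\leq\sinc$ on $[0,\pi]$,
\begin{equation*}
	\sin r=\rho\,\sinc\rho\,\cos y+y\,\sinc y\,\cos\rho\leq r\,\sinc\rho\,\sinc y,
\end{equation*}
so $\sinc r\leq\sinc\rho\,\sinc(\rho-r)$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cells}]
Let $Z=\{|\theta_v|\leq\tau\}$, so that $\sigma(Z)=1-\Gamma(\tau)$. For $h\in Y$, let $C_h^*\supset C_h$ be the cell of $h$ when the points of $X$ are discarded. The cells $C_h^*$ overlap in null sets, so it is enough to prove that
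\begin{equation}\label{onecell}
	\sigma(C_h)\leq\sigma(C_h^*\cap Z).
\end{equation}

Fix $W$ orthogonal to $h$ and $v$ with $|W|<\pi$, and define $p_t$ as in Lemma \ref{monotone}. Put
\begin{equation*}
	I=\{t:p_t\in C_h\},\qquad I^*=\{t:p_t\in C_h^*\}.
\end{equation*}
By Lemma \ref{monotone}, $I^*$ is empty or an interval symmetric about $0$. The set $I$ is contained in $I^*$, and its diameter is at most $2\tau$ because $C_h$ is not tall. So the measure of $I$ is at most the length of the symmetric interval $I^*\cap[-\tau,\tau]$. The Jacobian $J(t)=(\sinc|W+tv|)^{m-1}$ of $\exp_h$ is even and decreases with $|t|$. Consequently
\begin{equation}\label{fibre}
	\int_IJ(t)\,dt\leq\int_{I^*\cap[-\tau,\tau]}J(t)\,dt.
\end{equation}
For $|t|\leq\tau$ we have
\begin{equation*}
	|\langle v,p_t\rangle|=|t|\sinc|W+tv|\leq\sin|t|\leq\sin\tau,
\end{equation*}
so $p_t\in Z$. Integrating (\ref{fibre}) over $W$ now gives (\ref{onecell}).
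\end{proof}

\section{The Case of Equality in Theorem \ref{mainthm}}

We keep the notation of Section 2 and assume that $\sigma(U)=\Gamma(\tau)$. It is enough to show that all the axes agree up to sign. Indeed, the union of the segments is then $\{\theta_v\in I\}$, where $I$ is a finite union of nondegenerate closed intervals of total length at most $2\tau$. The density of the latitude is proportional to $(\cos\theta)^{m-1}$, which strictly decreases with $|\theta|$. So equality forces $I=[-\tau,\tau]$.

We first let $\varepsilon$ tend to $0$ in Proposition \ref{location}.

\begin{lemma}\label{limit}
For every $x_0\in U$ there are continuous functions $f_1,\dots,f_n$ on $\Sph$ whose sum $F$ has the following properties.
\begin{itemize}
	\item[(i)] $F$ attains its maximum $M$ at $x_0$ and is subharmonic in $U$.
	\item[(ii)] $(f_k\circ\gamma)''\geq-\lambda_k+\mathbf{1}_{S_k}(\gamma)(\vartheta_k')^2$ for every $k$ and every great circle $\gamma$.
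	\item[(iii)] If $F=M$ at some point of a component of $U$, then every $f_k$ is constant on that component.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B_j$ be the closed cap of radius $1/j$ about $x_0$, and put $O_j=U\setminus B_j$. Then $\sigma(O_j)<\Gamma(\tau)$, so we can choose positive $\varepsilon_j\to0$ with $(1+2\varepsilon_j)\tau<\pi/2$ and
\begin{equation*}
	(1+\varepsilon_j)\sigma(O_j)\leq\Gamma((1+2\varepsilon_j)\tau).
\end{equation*}
Theorem \ref{existence} gives $(1+2\varepsilon_j)\tau$-creased functions $u_{k,j}$ with axis $v_k$ for the measure $(1+\varepsilon_j)\sigma|_{O_j}$. By Proposition \ref{location}, the function $\sum_k(\lambda_ku_{k,j}+(1+\varepsilon_j)g_k)$ attains its maximum in $B_j$.

By Lemma \ref{compact}, we may assume that each $u_{k,j}$ converges uniformly to a $\tau$-creased function $u_k$ that satisfies (\ref{mass}) for $\sigma|_U$. Put $f_k=\lambda_ku_k+g_k$. Then $F$ attains its maximum at $x_0$. By Lemmas \ref{spread} and \ref{laplace}, all the $u_k$ and $g_k$ are subharmonic in $U$. This gives (i), and (ii) follows from (\ref{second}).

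In the situation of (iii), $F$ is constant on the component by the strong maximum principle. So the subharmonic functions $u_k$ and $g_k$ are all harmonic there. By Lemmas \ref{spread} and \ref{laplace}, they are constant.
\end{proof}

\begin{proof}[Proof of the equality statement in Theorem \ref{mainthm}]
Suppose that the axes do not all agree up to sign. We will follow a meridian across a band of parallel segments, from one component of $U$ to another.

The boundary of each segment consists of one or two spheres of dimension $m-1$. Two such spheres with different axes meet in a set of dimension at most $m-2$, and finitely many such sets cannot separate $\Sph$. Hence the boundary of $S_1\cup\dots\cup S_n$ contains a point $y$ that lies on boundary spheres with just one axis $\pm v$. Let $E$ be the union of the segments with this axis, and call the remaining segments \emph{oblique}. No oblique segment meets a small neighbourhood of $y$, and $y$ lies on a boundary sphere $\Sigma$ of $E$.

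Let $\gamma$ be a meridian of $v$ that enters $E$ at a point $\gamma(0)\in\Sigma$ near $y$. Let $s_1>0$ be the largest number with $\gamma([0,s_1])\subset E$. Then $\gamma(s_1)$ lies on a boundary sphere $\Sigma'$ of $E$, possibly equal to $\Sigma$, and $\gamma(0)\mapsto\gamma(s_1)$ is a homeomorphism from $\Sigma$ to $\Sigma'$. The boundaries and equators of the oblique segments meet $\Sigma$ and $\Sigma'$ in closed nowhere dense sets. So we may choose $\gamma$ in such a way that $\gamma(0)$ and $\gamma(s_1)$ avoid all of them.

Take $\eta>0$ with $\gamma([-\eta,0))\subset U$, and apply Lemma \ref{limit} with $x_0=\gamma(-\eta)$. By (iii), every $f_k\circ\gamma$ is constant on $[-\eta,0]$, and $F(\gamma(0))=M$. By (ii), the left derivative of $f_k\circ\gamma$ never exceeds the right one. It follows that at any maximum point of $F$ on $\gamma$, the derivative of $F\circ\gamma$ is $0$ and each $f_k\circ\gamma$ is differentiable.

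On $(0,s_1)$ the curve $\gamma$ runs inside $E$. Summing (ii) gives
\begin{equation}\label{chain}
	(F\circ\gamma)''\geq-1+\sum_{k=1}^n\mathbf{1}_{S_k}(\gamma)(\vartheta_k')^2\geq0\qquad\text{on }(0,s_1),
\end{equation}
where the segments in $E$ alone contribute at least $1$ to the sum. Since $F\circ\gamma\leq M$ has value $M$ and derivative $0$ at $0$, it equals $M$ on $[0,s_1]$. So equality holds throughout (\ref{chain}), and hence in (ii) on $(0,s_1)$. For every oblique segment $S_j$ we conclude that
\begin{equation}\label{oblique}
	\mathbf{1}_{S_j}(\gamma)(\vartheta_j')^2=0\ \text{ a.e.}\qquad\text{and}\qquad(f_j\circ\gamma)''=-\lambda_j\qquad\text{on }(0,s_1).
\end{equation}

As $\gamma$ does not lie in the equator of $v_j$, the zeros of $\vartheta_j'$ are isolated. So by (\ref{oblique}), $\gamma([0,s_1])$ misses the interior of $S_j$, and by the choice of $\gamma$ we have $\gamma(s_1)\notin S_j$. Hence there is a small open cap $D\subset U$, centred at a point of $\gamma$ beyond $\gamma(s_1)$, with $\gamma(s_1)$ on its boundary.

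The function $F$ is subharmonic in $D$ and equals $M$ at $\gamma(s_1)$. If $F<M$ throughout $D$, then Hopf's boundary lemma would make the derivative of $F\circ\gamma$ at $s_1$ negative, whereas it is $0$. So $F=M$ somewhere in $D$, and by (iii) every $f_k$ is constant on $D$.

Thus, for an oblique segment $S_j$, the function $f_j\circ\gamma$ has derivative $0$ at both $0$ and $s_1$. By (\ref{oblique}) these two derivatives differ by $\lambda_js_1>0$, a contradiction.
\end{proof}

\section{The Proof of Theorem \ref{thm2}}

We again maximize a sum of functions, one for each $k$. This time the summands are polynomials in $\langle v_k,x\rangle$, and we add up second derivatives in $q$ orthogonal directions. Let
\begin{equation*}
	\mathcal{L}\phi(t)=(1-t^2)\phi''(t)-qt\phi'(t),
\end{equation*}
which is the Laplacian of $\Sph^q$ acting on functions of one coordinate.

\begin{lemma}\label{ode}
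Let $\psi$ be a polynomial that is nonnegative on $[-1,1]$, and put $c=\int\psi\,d\sigma_q$. Then there is a polynomial $\phi$ such that
\begin{equation*}
	\mathcal{L}\phi=\psi-c\qquad\text{and}\qquad qt\phi'(t)\leq c\quad\text{for all }t\in[-1,1].
\end{equation*}
\end{lemma}

We first deduce the theorem from the lemma.

\begin{proof}[Lemma \ref{ode} implies Theorem \ref{thm2}]
By the Weierstrass approximation theorem, there are polynomials $\psi_k$, nonnegative on $[-1,1]$ and at least $1$ on $E_k$, whose integrals $c_k=\int\psi_k\,d\sigma_q$ satisfy $\sum c_k<1$. Let $\phi_k$ be given by Lemma \ref{ode}, and let $x$ maximize
\begin{equation*}
	\sum_{j=1}^n\phi_j(\langle v_j,x\rangle)
\end{equation*}
over $\Sph^m$. Put $t_j=\langle v_j,x\rangle$ and fix $k$. Since $q\leq m$, there are orthonormal vectors $e_1,\dots,e_q$ in $x^\perp$ whose span contains $v_k-t_kx$. For each $j$, put $b_j=\sum_i\langle v_j,e_i\rangle^2$ and
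\begin{equation*}
	Q_j=\sum_{i=1}^q\frac{d^2}{ds^2}\Big|_{s=0}\phi_j\bigl(\langle v_j,x\cos s+e_i\sin s\rangle\bigr)=b_j\phi_j''(t_j)-qt_j\phi_j'(t_j).
\end{equation*}
The last expression is an affine function of $b_j$, and $0\leq b_j\leq1-t_j^2$. Its values at the two ends of this interval are $-qt_j\phi_j'(t_j)$ and $\psi_j(t_j)-c_j$, both of which are at least $-c_j$. Hence $Q_j\geq-c_j$ for all $j$. Moreover $b_k=1-t_k^2$, so $Q_k=\psi_k(t_k)-c_k$. As $x$ is a maximum point,
\begin{equation*}
	0\geq\sum_{j=1}^nQ_j\geq\psi_k(t_k)-\sum_{j=1}^nc_j.
\end{equation*}
Thus $\psi_k(t_k)<1$, and $t_k\notin E_k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ode}]
For $i\geq1$, the polynomial $\mathcal{L}t^i$ has leading term $-i(i+q-1)t^i$, which is nonzero. So there is a polynomial $\phi$ for which $\psi-\mathcal{L}\phi$ is a constant. The density of $\sigma_q$ is proportional to $(1-t^2)^{q/2-1}$, and
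\begin{equation}\label{divergence}
	(1-t^2)^{q/2-1}\mathcal{L}\phi=\bigl((1-t^2)^{q/2}\phi'\bigr)'.
\end{equation}
Hence $\int\mathcal{L}\phi\,d\sigma_q=0$, and the constant is $c$. For $0\leq t<1$, integrating (\ref{divergence}) from $t$ to $1$ gives
\begin{align*}
	qt\,(1-t^2)^{q/2}\phi'(t)&=qt\int_t^1(c-\psi(s))(1-s^2)^{q/2-1}\,ds\\
	&\leq c\int_t^1qs\,(1-s^2)^{q/2-1}\,ds=c\,(1-t^2)^{q/2}.
\end{align*}
So $qt\phi'(t)\leq c$ on $[0,1)$, and at $t=1$ by continuity. Replacing $t$ by $-t$ gives the same bound on $[-1,0]$.
\end{proof}

\bibliographystyle{amsplain}

\begin{thebibliography}{99}

\bibitem{BP}
E.~Bakaev and A.~Polyanskii, \emph{Optimal partial plank coverings}, arXiv:2607.27483 (2026).

\bibitem{Ball91}
K.~Ball, \emph{The plank problem for symmetric bodies}, Invent. Math. \textbf{104} (1991), 535--543.

\bibitem{Ball01}
K.~Ball, \emph{The complex plank problem}, Bull. London Math. Soc. \textbf{33} (2001), 433--442.

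\bibitem{Bang}
T.~Bang, \emph{A solution of the ``plank problem''}, Proc. Amer. Math. Soc. \textbf{2} (1951), 990--993.

\bibitem{Bezdek}
K.~Bezdek, \emph{Tarski's plank problem revisited}, Geometry---Intuitive, Discrete, and Convex, Bolyai Soc. Math. Stud., vol.~24, Springer, 2013, pp.~45--64.

\bibitem{Cabre}
X.~Cabr\'e, \emph{Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. \textbf{50} (1997), 623--665.

\bibitem{CMS}
D.~Cordero-Erausquin, R.~J. McCann, and M.~Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. \textbf{146} (2001), 219--257.

\bibitem{FT}
L.~Fejes T\'oth, \emph{Research problems: Exploring a planet}, Amer. Math. Monthly \textbf{80} (1973), 1043--1044.

\bibitem{GOP}
D.~Galicer, O.~Ortega-Moreno, and D.~Pinasco, \emph{Strong polarization and entropy}, arXiv:2606.02567 (2026).

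\bibitem{GKP1}
A.~Glazyrin, R.~Karasev, and A.~Polyanskii, \emph{Covering by planks and avoiding zeros of polynomials}, Int. Math. Res. Not. IMRN (2023); arXiv:2112.05382.

\bibitem{GKP2}
A.~Glazyrin, R.~Karasev, and A.~Polyanskii, \emph{Extensions of polynomial plank covering theorems}, Bull. London Math. Soc. \textbf{56} (2024); arXiv:2211.10886.

\bibitem{JP}
Z.~Jiang and A.~Polyanskii, \emph{Proof of L\'aszl\'o Fejes T\'oth's zone conjecture}, Geom. Funct. Anal. \textbf{27} (2017), 1367--1377.

\bibitem{KKM}
B.~Knaster, C.~Kuratowski, and S.~Mazurkiewicz, \emph{Ein Beweis des Fixpunktsatzes f\"ur $n$-dimensionale Simplexe}, Fund. Math. \textbf{14} (1929), 132--137.

\bibitem{Kun}
D.~Kunisky, \emph{A revision of Litvak's conjecture on Gaussian minima and a volumetric zone conjecture}, arXiv:2605.02023 (2026).

\bibitem{Loeper}
G.~Loeper, \emph{Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna}, Arch. Ration. Mech. Anal. \textbf{199} (2011), 269--289.

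\bibitem{MOM}
\'A.~D. Mart\'inez and O.~Ortega-Moreno, \emph{Polarization problems and Coxeter systems}, arXiv:2605.28744 (2026).

\bibitem{McCann}
R.~J. McCann, \emph{Polar factorization of maps on Riemannian manifolds}, Geom. Funct. Anal. \textbf{11} (2001), 589--608.

\bibitem{Moese}
H.~Moese, \emph{Przyczynek do problemu A.~Tarskiego: ``O stopniu r\'ownowa\.zno\'sci wielok\c{a}t\'ow''}, Parametr \textbf{2} (1932), 305--309.

\bibitem{OM}
O.~Ortega-Moreno, \emph{An optimal plank theorem}, Proc. Amer. Math. Soc. \textbf{149} (2021), 1225--1237.

\bibitem{Zhao}
Y.~Zhao, \emph{Exploring a planet, revisited}, Amer. Math. Monthly \textbf{129} (2022), 678--680.

\end{thebibliography}

\end{document}
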